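\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\rmL}{\mathrm L}
\newcommand{\sfT}{\mathsf T}
\newcommand{\sfR}{\mathsf R}
\newcommand{\sfd}{\mathsf d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\par\medskip\noindent\emph{\textbf{Step #1.} #2}}

\title{Lyapunov weights for an open gas of hard spheres\\ and the stationary Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

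\begin{document}
\maketitle

\begin{abstract}
We consider hard spheres in a bounded three-dimensional domain whose boundary is in contact with particle reservoirs, with arbitrary profiles of density and temperature. We work in the Boltzmann--Grad scaling, at a large but fixed Knudsen number. A Foster--Lyapunov estimate controls the spheres whose history contains a recollision, with no comparison to a Gibbs measure. In the presence of a uniform force field such as gravity, we deduce that the Boltzmann equation is valid uniformly in time, and that the unique non-equilibrium steady state of the gas converges to a solution of the stationary Boltzmann equation. Without a field, the stationary solution is obtained on time scales which diverge like the logarithm of the number of spheres.
\end{abstract}

\section{Introduction and main results}\label{Sec:intro}

Fifty years after Lanford's theorem~\cite{Lan}, the derivation of the Boltzmann equation from the dynamics of hard spheres is well understood on bounded time intervals. The original short time result (see~\cite{CIP,GST}) has been adapted to some domains with walls~\cite{Dol,LB}. In the whole space and on the torus, Deng, Hani and Ma~\cite{DHM1,DHM2} have extended it to the lifespan of regular solutions, on intervals which may grow like a power of $\log|\log\eps|$, where $\eps$ is the diameter. See~\cite{OAI} for the corresponding fluctuations. All times can be reached for a cloud which disperses in the vacuum~\cite{IP}. Many applications of kinetic theory, however, concern \emph{steady flows} maintained by the boundary. Their justification has two parts:
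\begin{enumerate}
\item[(1)] for a fixed $\eps$, the particle system has to settle into a steady state as $t\to+\infty$,
\item[(2)] as $\eps\to0$, this state has to be described by the stationary Boltzmann equation.
\end{enumerate}
We refer to~\cite{BLR,EM} for background on this problem. Part (1) was obtained in~\cite{GKI} for a class of smooth repulsive forces. Stationary kinetic equations have been derived for the Lorentz gas, where the limit is linear~\cite{LS,BNPP}, and for particle models with random collisions~\cite{CP,CPW}. For hard spheres out of equilibrium, we know of no such derivation.

There are two obstacles. First, the steady state is not explicit, so that \emph{a priori} bounds cannot be inherited from an invariant Gibbs measure as in~\cite{BGS}. Second, every unlikely event eventually occurs. It is therefore not enough to prove that recollisions are rare: the correlations they create have to be evacuated faster than they spread.

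A difficulty of the first kind has been solved for kinetic Fokker--Planck equations by Bouin, Dolbeault and Ziviani~\cite{BDZ}. They replace a pointwise bound by the equilibrium with a moment estimate which is uniform in time. This estimate follows from a \emph{Foster--Lyapunov condition} for a weight built on the Hamiltonian energy and corrected by $x\cdot v$. We apply their idea to a random part of the gas, namely the spheres affected by a recollision, and show that it removes both obstacles.

\medskip Let $\Omega\subset\R^3$ be a bounded domain of class $\mathrm C^2$ with outer normal $\mathsf n$, and let $F\in\R^3$ be a constant force. An \emph{arrival} is a point $\xi=(t,x,v)\in\R\times\partial\Omega\times\R^3$ such that $v\cdot\mathsf n(x)<0$. The reservoirs are described by a Poisson process $\eta$ of arrivals with intensity
\[
\lambda(\mathrm d\xi):=\alpha\,\eps^{-2}\,\one_{t>0}\,g(x,v)\dd\xi\quad\mbox{where}\quad\mathrm d\xi:=|v\cdot\mathsf n(x)|\dd t\dd\sigma(x)\dd v\,.
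\]
The domain is empty at $t=0$. An arrival creates a sphere of diameter $\eps$, centre $x$ and velocity $v$, unless this sphere would overlap another one, in which case the arrival is \emph{refused}. The spheres move with acceleration $F$, collide elastically, and are removed when their centre reaches $\partial\Omega$. Inside $\Omega$ the motion is deterministic. The parameter $\alpha\in(0,1]$ is the inverse Knudsen number and does not depend on $\eps$. We assume that $g$ is measurable and that, for some $\kappa>0$,
\begin{equation}\label{Hyp}
\Omega\subset\{|x|<1\}\,,\quad|F|\le1\,,\quad\kappa\,\one_{|v|\le3}\le g(x,v)\le e^{-|v|^2}\,.
\end{equation}
After a choice of units, this covers all Maxwellian reservoirs whose mean velocity is bounded and whose density and temperature are bounded from above and below. In particular, temperature differences need not be small. Our object of study is the empirical measure
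\[
\pi^\eps_t:=\eps^2\sum_i\delta_{(x_i(t),v_i(t))}\,.
\]

The expected limit is the solution of the \emph{Boltzmann equation}
\begin{equation}\label{Boltz}
\partial_tf+\sfT f=Q^+(f)-f\,\sfR f\,,\qquad f=\alpha\,g\quad\mbox{if}\quad x\in\partial\Omega\,,\ v\cdot\mathsf n(x)<0\,,
\end{equation}
where $\sfT:=v\cdot\nabla_x+F\cdot\nabla_v$ and
\[
Q^+(f)(v):=\iint_{\R^3\times\mathbb S^2}b\,f(v')\,f(w')\dd w\dd\omega\,,\quad\sfR f(v):=\iint_{\R^3\times\mathbb S^2}b\,f(w)\dd w\dd\omega\,,
\]
with $b:=((v-w)\cdot\omega)_+$, $v':=v-b\,\omega$ and $w':=w+b\,\omega$. Solutions are understood along characteristics. We set $\jp v:=1+|v|$ and $h(v):=1+1/|v|$, and write $\mathsf a\lesssim\mathsf b$ if $\mathsf a\le C\,\mathsf b$. The constants $C$ and $c$ are positive and depend only on $\Omega$ and $\kappa$, unless a subscript indicates otherwise. Boundary value problems at large Knudsen number are classical (see~\cite{Mas}). We shall need the following version.

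\begin{proposition}\label{Prop:Boltz} Assume~\eqref{Hyp} and let $\alpha$ be small enough. In the class
\begin{equation}\label{Class}
0\le f\le18\,e^4\,\alpha\,h(v)\,e^{-|v|^2}\,,
\end{equation}
Equation~\eqref{Boltz} has a unique solution $f$ such that $f(0)=0$, and a unique stationary solution $f_\star$. Moreover,
\[
\|f(t)-f_\star\|_{\rmL^1(\Omega\times\R^3)}\lesssim\alpha\,e^{-c\,\alpha\,t}\quad\forall\,t\ge0\,.
\]
\end{proposition}

We compare a random measure $\pi$ with a function $f$ by means of
\[
\sfd(\pi,f):=\sup_{|\varphi|\le1}\EE\,\Big|\int\varphi\dd\pi-\iint\varphi\,f\dd x\dd v\Big|\,,
\]
where the supremum is taken over all measurable functions. Convergence for $\sfd$ contains both the law of large numbers and the $\rmL^1$ convergence of the one-particle density.

\begin{theorem}\label{Thm:main} Assume~\eqref{Hyp}. There are $\alpha_0>0$ and $c_0>0$, depending only on $\Omega$ and $\kappa$, such that for any $\alpha\in(0,\alpha_0]$ we have
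\[
\lim_{\eps\to0}\ \sup_{0\le t<T_\eps}\sfd\big(\pi^\eps_t,f(t)\big)=0
\]
in both of the following cases:
\begin{enumerate}
\item[\rm(a)] $T_\eps=+\infty$, if $\alpha\le\alpha_0\,|F|$,
\item[\rm(b)] $T_\eps=c_0\,|\log\eps|/\alpha$, for any $F$, including $F=0$.
\end{enumerate}
\end{theorem}

In Case (a) the limits $t\to+\infty$ and $\eps\to0$ can be exchanged, which answers (1) and (2).

\begin{corollary}\label{Cor:NESS} Assume~\eqref{Hyp} and $\alpha\in(0,\alpha_0]$.
\begin{enumerate}
\item[\rm(a)] Let $\alpha\le\alpha_0\,|F|$. For any $\eps>0$ the gas has a unique invariant probability measure, to which it converges in total variation. If $\pi^\eps_\star$ is the empirical measure in this steady state, then
\[
\lim_{\eps\to0}\sfd(\pi^\eps_\star,f_\star)=0\,.
\]
\item[\rm(b)] For any $F$, we have $\sfd(\pi^\eps_{t_\eps},f_\star)\to0$ whenever $t_\eps\to+\infty$ and $t_\eps<c_0\,|\log\eps|/\alpha$.
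\end{enumerate}
\end{corollary}

The smallness of $\alpha$ is the counterpart of the short time in~\cite{Lan} and of the large mean free path in~\cite{IP}. The mean free time is of order $1/\alpha$, so that Case (b) covers a number of mean free times of order $|\log\eps|$. The field has a single role. Without it, the dissipation in our Lyapunov inequality degenerates at $v=0$, and we cannot exclude that a cold cloud of correlated spheres stays in $\Omega$. For this reason, we do \emph{not} obtain Corollary~\ref{Cor:NESS}~(a) when $F=0$. Moderate Knudsen numbers and diffusely reflecting walls are not covered either.

The proof uses the decomposition of the gas into \emph{dynamical clusters}, which goes back to Sinai~\cite{Sin} and has been studied in the Boltzmann--Grad scaling in~\cite{PSW,BGSS}. We expand only those clusters whose collision graph is a tree. Their weights are summable uniformly in time (Section~\ref{Sec:Trees}), because of an estimate which also proves Proposition~\ref{Prop:Boltz} (Section~\ref{Sec:Boltz}). The other clusters are not expanded at all. They are controlled by the Lyapunov weight (Section~\ref{Sec:Lyapunov}), which is compatible with any number of recollisions thanks to the monotonicity of $\sum_ix_i\cdot v_i$, a property already exploited in~\cite{IP}. Finally, the trees form a hard-core gas, whose correlations we estimate with a recursion inspired by Michelen and Perkins~\cite{MP} (Section~\ref{Sec:Decorrelation}).

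\section{Weighted estimates for the Boltzmann equation}\label{Sec:Boltz}

\subsection{Flights and weights}

A \emph{flight} is a maximal piece of a trajectory $\dot x=v$, $\dot v=F$ contained in $\Omega$. We identify it with its entry point $\xi$. By Liouville's theorem, the restriction of $\mathrm d\xi$ to the flights in progress at a given time is the Lebesgue measure $\mathrm dx\dd v$ at that time. To a flight we attach its energy and a generalized length,
\[
E:=\tfrac12\,|v|^2+1-F\cdot x\in\big[\tfrac12\,|v|^2,\tfrac12\,|v|^2+2\big]\quad\mbox{and}\quad\chi:=1+\int\jp{v(s)}\dd s\,.
\]
By Markov's inequality, a quadratic polynomial bounded by $1$ on an interval of length $\tau$ has a derivative bounded by $8/\tau$ there. Hence, at \emph{any} time $s$ of a flight of duration $\tau$,
\begin{equation}\label{Flight}
\tau\,|v(s)|\le8\quad\mbox{and}\quad\chi\le9\,h(v(s))\,.
\end{equation}
The singularity of $h$ is averaged out by collisions. A \emph{slab} is the region between two parallel planes.

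\begin{lemma}\label{Lem:Coll} Let $H:=h(w)\,h(v')\,h(w')$, let $u$ be one of $w$, $v'$, $w'$, and let $S$ be a slab of width $\delta$. For any $v\in\R^3$, we have
\[
\iint b\,e^{-|w|^2/2}\,H^{5/4}\dd w\dd\omega\lesssim\jp v\quad\mbox{and}\quad\iint\one_{u\in S}\,b\,e^{-|w|^2/2}\,H^{9/8}\dd w\dd\omega\lesssim\delta^{1/10}\,\jp v\,.
\]
\end{lemma}
\begin{proof} Write $v',w'=\frac12\,(v+w)\pm\frac12\,|v-w|\,\varsigma$ with $\varsigma\in\mathbb S^2$, so that $b\dd\omega=\frac14\,|v-w|\dd\varsigma$. The larger of $|v'|$ and $|w'|$ is at least $|w|/\sqrt2$, which gives $H\lesssim h(w)^2\,(h(v')+h(w'))$. The mean of $|\cdot|^{-5/4}$ on any sphere of radius $r$ is at most $C\,r^{-5/4}$. Up to a constant, the first integral is thus bounded by
\[
\int_{\R^3}\big(|v-w|+|v-w|^{-1/4}\big)\,h(w)^{5/2}\,e^{-|w|^2/2}\dd w\lesssim\jp v\,,
\]
because $1/4+5/2<3$. If $u=v'$ or $u=w'$, the set $\{\varsigma:u\in S\}$ has area at most $C\,\delta/|v-w|$. Hence $\iint\one_{u\in S}\,b\,e^{-|w|^2/2}\dd w\dd\omega\lesssim\delta\,\jp v$, and this is also true if $u=w$. H\"older's inequality with exponents $10$ and $10/9$ gives the second estimate.
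\end{proof}

\subsection{Proof of Proposition~\ref{Prop:Boltz}}

The first two steps apply both to the evolution problem on a bounded time interval and to the stationary problem. In the first case, we extend functions by $0$ for $t\le0$.

\step1{An invariant set.} Let $\Psi f$ be the solution $u$ of $(\partial_t+\sfT)\,u=Q^+(f)-u\,\sfR f$ with the prescribed entry data. Assume that $0\le f\le2\,e^4\,\alpha\,\chi\,e^{-2E}$. The conservation of energy,~\eqref{Flight} and Lemma~\ref{Lem:Coll} give $Q^+(f)\lesssim\alpha^2\,\jp v\,e^{-2E}$. Since $g\le e^4\,e^{-2E}$, an integration along the flight yields
\[
0\le\Psi f\le\alpha\,(e^4+C\,\alpha\,\chi)\,e^{-2E}\le2\,e^4\,\alpha\,\chi\,e^{-2E}
\]
for $\alpha$ small. This bound implies~\eqref{Class}.

\step2{Contraction.} If $f$ and $\tilde f$ satisfy~\eqref{Class}, let
\[
D:=|Q^+(f)-Q^+(\tilde f)|+18\,e^4\,\alpha\,h\,e^{-|v|^2}\,\sfR|f-\tilde f|\,.
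\]
After exchanging $(v,w)$ and $(v',w')$ in the first term, Lemma~\ref{Lem:Coll} shows that
\begin{equation}\label{Contr}
\int\chi\,D\dd v\lesssim\alpha\int\jp v\,|f-\tilde f|\dd v\,.
\end{equation}
For $f$ and $\tilde f$ as in Step~1, we have $(\partial_t+\sfT)\,|\Psi f-\Psi\tilde f|\le D$ with zero entry data. The integral of $\jp v\,|\Psi f-\Psi\tilde f|$ over a flight is thus at most that of $\chi\,D$. Hence $\Psi$ is a contraction for the $\rmL^1$ norm with weight $\jp v$. This proves existence, and the same estimate applied to two solutions proves uniqueness.

\step3{Lower bound and decay.} If $1\le|v|\le2$, the flight through $(x,v)$ lasts at most $8$, enters with a speed less than $3$, and satisfies $\chi\le18$. Since $\sfR f\lesssim\alpha\,\jp v$, we obtain $f\ge c\,\alpha$ for such velocities if $t>8$. As a consequence,
\begin{equation}\label{Lower}
\sfR f\ge c\,\alpha\,\jp v\quad\mbox{for}\quad t>8\,,\quad\mbox{and likewise}\quad\sfR f_\star\ge c\,\alpha\,\jp v\,.
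\end{equation}
With $\tilde f=f_\star$, we have $(\partial_t+\sfT+\sfR f_\star)\,|f-f_\star|\le D$. Define $\chi_+(x,v)$ as $\chi$, but using only the part of the flight after $(x,v)$. Then $1\le\chi_+\le\chi$ and $\sfT\chi_+=-\jp v$. By~\eqref{Contr} and~\eqref{Lower}, the function $Y:=\iint\chi_+\,|f-f_\star|\dd x\dd v$ satisfies
\[
Y'\le-\,c\,\alpha\,Y-(1-C\,\alpha)\iint\jp v\,|f-f_\star|\dd x\dd v\le-\,c\,\alpha\,Y\,.
\]
We conclude with $Y(0)\lesssim\alpha\int h^2\,e^{-|v|^2}\dd v\lesssim\alpha$.\qed

\section{Weighted bounds on trees}\label{Sec:Trees}

\subsection{Clusters, trees and chains}\label{Sec:Def}

Let us first explain why the evolution is well defined. By Alexander's theorem (see~\cite{Ale} and~\cite[Chapter~4]{CIP}), almost every configuration of finitely many hard spheres in $\R^3$ has a global motion, whose collisions are binary, non-grazing and locally finite in time, and the flow preserves the Lebesgue measure. The force $F$ is removed by passing to a falling frame. Between two boundary events, our gas follows this flow. By induction, the joint law of the time of a boundary event and of the configuration just after it is absolutely continuous, with respect to $\mathrm d\xi$ for the sphere on $\partial\Omega$ and to the Lebesgue measure for the other ones. The exceptional null sets are therefore almost surely avoided. We disregard them from now on, as well as grazing or simultaneous events.

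On finite sets of arrivals, let $\widehat\lambda:=\sum_n\lambda^{\otimes n}/n!$. The \emph{Mecke formula}~\cite[Theorem~4.4]{LP} states that, for $\Phi\ge0$,
\begin{equation}\label{Mecke}
\EE\sum_{B\subset\eta\ {\rm finite}}\Phi(B,\eta\setminus B)=\int\EE\,\Phi(B,\eta)\,\widehat\lambda(\mathrm dB)\,.
\end{equation}

The trajectory of a refused arrival is, by convention, a single point of space-time. Two trajectories \emph{touch} if they are at distance at most $\eps$ at some common time. The \emph{clusters at time $t$} are the connected components of the set of arrivals prior to $t$, for the relation of touching before $t$. Two properties follow by induction on the events:
\begin{itemize}
\item up to time $t$, a union of clusters evolves as if it were alone,
\item if the separate evolutions of two sets of arrivals do not touch before $t$, then their joint evolution is the superposition of the two, up to time $t$.
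\end{itemize}
A cluster of $n$ arrivals is \emph{regular} if it has had no refusal and exactly $n-1$ collisions. Otherwise it is \emph{irregular}, and so are its spheres. An irregular sphere remains irregular until it leaves $\Omega$.

A \emph{tree} with horizon $t\in(0,+\infty]$ is a set of $n\ge1$ arrivals in $(0,t)$, together with a list of $n-1$ collisions which occur before $t$ and connect them. At all other encounters, the spheres go through each other. Trees are measured by $\widehat\lambda$ and the counting measure on lists. The trajectories, stopped at $t$, are cut by the collisions into $3n-2$ \emph{arcs}, and each arc is carried by a flight. The four arcs which meet at a collision are said to be \emph{adjacent}.

A tree is \emph{genuine} if no two non-adjacent arcs touch. Genuine trees are exactly the sets of arrivals which, left alone, form one regular cluster at time $t$. We denote by $\nu_t$ the restriction of $\widehat\lambda$ to these sets. We write $B\not\sim B'$ if two families of trajectories touch before $t$, and $B\sim B'$ otherwise.

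A \emph{chain} is a sequence $(B_0,\dots,B_j)$ of trees, with $j\ge0$, such that $B_{i-1}\not\sim B_i$ for each $i$. Chains carry the product measure. The first contact between $B_{i-1}$ and $B_i$ is called a \emph{link}, and the two arcs involved in it are also said to be adjacent.

Given an arc $e$ with position $x(s)$ and velocity $v(s)$, a first contact with $e$ can occur in three ways. On the flights which make such a contact, the measure $\mathrm d\xi$ reads as follows:
\begin{equation}\label{Contact}
\begin{array}{lll}
{\rm(I)}&\mbox{the distance decreases to $\eps$ at time $s$:}&\eps^2\,b\dd s\dd w\dd\omega\,,\\[3pt]
{\rm(II)}&\mbox{the flight enters near $x(s)$:}&\one_{|y-x(s)|\le\eps}\,|w\cdot\mathsf n(y)|\dd s\dd\sigma(y)\dd w\,,\\[3pt]
{\rm(III)}&\mbox{$e$ enters near the flight, at time $s_0$:}&\one_{|y-x(s_0)|\le\eps}\dd y\dd w\,.
\end{array}
\end{equation}
Here $(y,w)$ is the state of the flight at the contact. In Case (I), which we call \emph{frontal}, $y=x(s)+\eps\,\omega$. Notice that $\sigma(\partial\Omega\cap\{|y-x|\le\eps\})\lesssim\eps^2$.

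\subsection{Coordinates}

A chain is \emph{rooted} if one of its arcs has been chosen. Starting from the root, we list the collisions and the links, which we call \emph{vertices}, so that each of them lies on an arc already met. This arc is the \emph{parent} of the vertex and of the new arcs it creates. All collisions of a tree are listed before the links which lead from it to new trees.

At a link, the new arc is called the \emph{partner}, and we use the coordinates~\eqref{Contact}. At a collision occurring at time $s$, the partner is the arc of the other sphere which lies on the same side of $s$ as the parent. Its velocity is $w$, and its position is $x(s)+\eps\,\omega$ if the parent ends at $s$, and $x(s)-\eps\,\omega$ if the parent starts at $s$. The two other new arcs have velocities $v'$ and $w'$.

The remaining information is combinatorial and is called the \emph{shape}. An arc has two ends and carries at most two links, so there are at most $C^n$ shapes with $n$ arrivals. The shape labels the arrivals, which cancels the factorials in $\widehat\lambda$. We denote by $\cE$ the sum of the energies $E$ of the $n$ arrivals.

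\begin{lemma}\label{Lem:Coord} For a given shape, the product of the measures $\mathrm d\xi$ of the arrivals is equal to the product of $\mathrm d\xi$ for the flight of the root, of $\eps^2\,b\dd s\dd w\dd\omega$ for each collision, and of~\eqref{Contact} for each link. Moreover, $\cE$ is the sum of the energies of the root and of all partners.
\end{lemma}
\begin{proof} It is enough to consider a single tree, as each further tree can be rooted at the arc by which it is attached. We argue by induction and remove the last collision of the list. If its parent is incoming, the partner is an arrival and the claim follows from~\eqref{Contact}.

If its parent is outgoing, the two incoming arcs are arrivals $\xi_1$ and $\xi_2$, and $\mathrm d\xi_1\dd\xi_2=\eps^2\,b\dd s\dd x\dd v\dd w\dd\omega$. This measure and the sum of the two energies are invariant under the collision. We can thus replace $\xi_1$ and $\xi_2$ by the flights of the parent and of the partner. The first one becomes an arrival of the smaller tree, and the second one is described by the time reversal of~\eqref{Contact}.
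\end{proof}

\subsection{Summability and rarity of recollisions}

For an arc $e$, let $\ell_e:=\int_e\jp{v(s)}\dd s$. For a rooted chain, let $W$ be the product over its links of $(1+\alpha\,\ell_e)^{-1}$, where $e$ is the parent of the link. For a single tree, $W=1$. For a set $\cS$ of flights, we define
\[
\mathfrak m(\cS):=\int_\cS\chi^{17/8}\,e^{-E}\dd\xi\,.
\]
By~\eqref{Flight}, the flights in progress at some time of a given unit interval form a set of measure $\mathfrak m\lesssim1$.

\begin{lemma}\label{Lem:Trees} Let $A\ge1$ and let $\alpha$ be small enough, depending on $A$. For any horizon, the integral over the rooted chains whose root is carried by a flight of $\cS$ satisfies
\begin{equation}\label{TreeBound}
\eps^2\int A^n\,e^{\cE/2}\,W\lesssim_A\alpha\,\mathfrak m(\cS)\,.
\end{equation}
The right-hand side can be multiplied by
\begin{enumerate}
\item[\rm(i)] $L^{-1/10}$, if we keep only the chains with $n>L$, or $\cE>L$, or $\chi>L$ for some arc other than the root,
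\item[\rm(ii)] $\eps$, if we keep only the chains having a link of type {\rm(III)},
\item[\rm(iii)] $\eps^{1/40}$, if we keep only the chains whose links are frontal and whose root touches a non-adjacent arc.
\end{enumerate}
\end{lemma}
\begin{proof} We compare the measure of the chains with a product of bounded kernels.

\step1{Proof of~\eqref{TreeBound}.} To a vertex with parent $e$, we associate the kernel
\[
K:=\begin{cases}\chi_e^{-1}\,b\,e^{-|w|^2/2}\,H^{9/8}\dd s\dd w\dd\omega&\mbox{for a collision}\,,\\[2pt]
(1+\ell_e)^{-1}\,\eps^{-2}\,e^{-|w|^2/2}\,h(w)^{17/8}\dd\xi&\mbox{for a link}\,.\end{cases}
\]
In the first line, $s$ ranges over the flight of $e$. In the second line, $\mathrm d\xi$ is given by~\eqref{Contact}. By Lemma~\ref{Lem:Coll}, and because $17/8<3$, each kernel has a mass at most $C$, whatever the earlier coordinates are.

A chain has $n-1$ vertices, so that the powers of $\eps$ cancel in~\eqref{TreeBound}. By Lemma~\ref{Lem:Coord},
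\[
e^\cE\prod_{\rm arrivals}g\le e^{4n}\,e^{-E({\rm root})}\prod_{\rm vertices}e^{-|w|^2/2}\,.
\]
We assign one factor $\alpha$ to each vertex. The normalization of $K$ then costs $\alpha\,\chi_e$ for a collision and, taking $W$ into account,
\[
\frac{\alpha\,(1+\ell_e)}{1+\alpha\,\ell_e}\le\min\{1,\alpha\,\chi_e\}\le(\alpha\,\chi_e)^{1/16}
\]
for a link. An arc created by a collision is the parent of at most one collision and two links. It thus costs at most $\chi_e^{9/8}$, which by~\eqref{Flight} is paid by the factor $H^{9/8}$ of the kernel that created it. The root and the arcs created by a link may have one more collision. They cost at most $\chi_e^{17/8}$, which is paid by $\mathfrak m$ or by $h(w)^{17/8}$.

For a given shape, the measure of the chains multiplied by $\eps^2\,e^\cE\,W$ is therefore at most
\begin{equation}\label{Product}
C^n\,\alpha^{1+(n-1)/16}\,\mathfrak m(\mathrm d\xi)\prod_{\rm vertices}K\,.
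\end{equation}
We integrate from the last vertex to the first one and sum over the shapes. For $\alpha$ small, this proves~\eqref{TreeBound} with a factor $2^n\,e^{\cE/2}$ to spare.

\step2{Proof of {\rm(i)} and {\rm(ii)}.} The spare factor takes care of the cases $n>L$ and $\cE>L$, and also of the choice of an arc or a vertex. If a new velocity is confined to a slab of width $\delta$, the mass of $K$ is at most $C\,\delta^{1/10}$. The slab may depend on $s$ and on the earlier coordinates. For a collision, this is Lemma~\ref{Lem:Coll}. For a link, it follows from H\"older's inequality since $\frac{17}8\cdot\frac{10}9<3$. By~\eqref{Flight}, an arc with $\chi>L\ge18$ is created with a speed at most $18/L$, which proves (i). A kernel of type (III) has a mass at most $C\,\eps$, which proves (ii).

\step3{Proof of {\rm(iii)}.} Using the spare factor again, we may assume that the speeds on all arcs are at most $V:=\eps^{-1/8}$. Let $e$ be the arc touched by the root, and let $e'$ be its parent. Since $e$ is not adjacent to the root, $e'$ is not the root. Denote by $x_0$, $x_{e'}$ and $x_e$ the three parabolas, extended to all times. Their relative velocities are constant. Let $s$ be the time of the vertex which creates $e$. One of three cases occurs.

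\smallskip\noindent$\bullet$ \emph{$|\dot x_{e'}-\dot x_0|\le\eps^{1/4}$.} The arc $e'$ is then created with a velocity in a slab of width $2\,\eps^{1/4}$, and we gain a factor $\eps^{1/40}$.

\smallskip\noindent$\bullet$ \emph{$|\dot x_{e'}-\dot x_0|>\eps^{1/4}$ and $|x_{e'}(s)-x_0(s)|\le2\,\eps^{1/2}$.} The time $s$ belongs to an interval of length at most $4\,\eps^{1/4}$. The density of $s$ under $K$ is at most $C\,V$ there, and we gain a factor $\eps^{1/8}$.

\smallskip\noindent$\bullet$ \emph{$|x_{e'}(s)-x_0(s)|>2\,\eps^{1/2}$.} The vector $r:=x_e(s)-x_0(s)$ satisfies $|r|\ge\eps^{1/2}$. The relative velocity $u:=\dot x_e-\dot x_0$ satisfies $|u|\le2\,V$, as we see at the time of the contact. The line $r+\R\,u$ passes within $\eps$ of the origin, so the angle between $\R\,u$ and $\R\,r$ is at most $C\,\eps^{1/2}$. The same is true with $r$ replaced by $x_{e'}(s)-x_0(s)$, which differs from $r$ by at most $\eps$ and depends only on $s$ and on earlier coordinates. Hence $e$ is created with a velocity in a slab of width $C\,\eps^{3/8}$, and we gain a factor $\eps^{3/80}$.
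\end{proof}

A chain is \emph{$L$-bounded} if $n$, $\cE$ and all values of $\chi$ on its arcs are at most $L$. It is \emph{degenerate} if it has a link which is not frontal, or two non-adjacent arcs which touch. Let $\cW_L(s)$ be the set of flights with $E\le L$ which enter between $s-3\,L^2$ and $s+3\,L^2$.

\begin{corollary}\label{Cor:Local} Consider the rooted chains whose root is in progress at a given time $s$, with the measure appearing in~\eqref{TreeBound}. Uniformly in $s$ and in the horizon:
\begin{enumerate}
\item[\rm(i)] the chains which are not $L$-bounded have measure $\lesssim_AL^{-1/10}$,
\item[\rm(ii)] the $L$-bounded degenerate chains have measure $\lesssim_{A,L}\eps^{1/40}$,
\item[\rm(iii)] for any function $\varrho\ge0$ on flights, the integral of $\sum_{\rm arcs}\varrho$ over the $L$-bounded chains is $\lesssim_{A,L}\int_{\cW_L(s)}\varrho\dd\xi$.
\end{enumerate}
\end{corollary}
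\begin{proof} Statement (i) follows from Lemma~\ref{Lem:Trees}~(i), since the roots with $\chi>L$ have measure $\mathfrak m\lesssim L^{-7/8}$. An $L$-bounded chain is connected and has at most $3\,L$ arcs, whose flights last at most $L$. All of these flights thus belong to $\cW_L(s)$. For any choice of the root, we have $(1+L)^{-L}\le W\le1$. We may therefore move the root to any other arc, at the price of a constant depending on $L$.

Statement (iii) is then~\eqref{TreeBound}. For (ii), if a link is not frontal, we place the root on the arc which enters $\Omega$ at this link and apply Lemma~\ref{Lem:Trees}~(ii). Otherwise, we place it on one of the two arcs which touch and apply Lemma~\ref{Lem:Trees}~(iii).
\end{proof}

\subsection{The Boltzmann solution as a sum over trees}

Let $f$ be given by Proposition~\ref{Prop:Boltz}. For a tree $B$ with finite horizon $t$, let
\[
\theta(B):=\sum_{\rm arcs}\int_e\sfR f\big(s,x(s),v(s)\big)\dd s\,.
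\]
For $s\le t$, let $f^\eps_t(s,x,v)$ be the density of the spheres present at time $s$ under the measure $\eps^2\,e^{-\theta}\,\nu_t$. We take the arc through $(s,x,v)$ as the root. By Lemma~\ref{Lem:Coord}, this density is given pointwise by
\begin{equation}\label{Series}
f^\eps_t(s,x,v)=\sum_{\rm shapes}\int\one_{\rm genuine}\prod_{\rm arcs}G_e\prod_{\rm collisions}b_k\dd s_k\dd w_k\dd\omega_k\,.
\end{equation}
Here $G_e$ vanishes unless $e$ lies in $\Omega$. In that case $G_e=\exp(-\int_e\sfR f)$, multiplied by the entry datum if $e$ starts on $\partial\Omega$. The entry datum is $\alpha\,g$ at positive times and $0$ at negative times.

\begin{lemma}\label{Lem:Series} If $\alpha$ is small enough, then $\displaystyle\lim_{\eps\to0}\ \sup_{0\le s\le t}\iint\jp v\,|f^\eps_t(s)-f(s)|\dd x\dd v=0$.
\end{lemma}
\begin{proof} By~\eqref{TreeBound} and~\eqref{Class}, both functions are at most $C\,h^{17/8}\,e^{-|v|^2/2}$, so we may ignore the weight $\jp v$. By Corollary~\ref{Cor:Local}~(i) and~(ii), we may also drop $\one_{\rm genuine}$. The resulting series makes sense for $\eps=0$. So do~\eqref{Product} and Corollary~\ref{Cor:Local}~(i), which are computations in coordinates.

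\step1{For $\eps=0$, the series is equal to $f$.} Along the flight through $(s,x,v)$, let $s_-$ be the entry time and let $s_+$ be the smaller of $t$ and the exit time. We have
\begin{align*}
f(s)&=f(s_-)\,e^{-\int_{s_-}^s\sfR f}+\int_{s_-}^se^{-\int_r^s\sfR f}\iint b\,f(v')\,f(w')\dd w\dd\omega\dd r\,,\\
1&=e^{-\int_s^{s_+}\sfR f}+\int_s^{s_+}e^{-\int_s^r\sfR f}\iint b\,f(w)\dd w\dd\omega\dd r\,.
\end{align*}
We multiply these identities and iterate. The first one is used on each new arc directed towards the past. The second one is inserted on each new arc directed towards the future, that is, on $w$ in the first line and on $v'$ and $w'$ in the second line.

After $k$ generations, we obtain a partial sum of the series and a remainder. The remainder consists of trees with at least $k$ collisions, in which some final arcs carry $1$ or $f\le2\,e^4\,\alpha\,\chi\,e^{-2E}$ in place of $G_e$. Such an arc is not the parent of a collision, so that one power of $\chi$ is available for it and~\eqref{Product} still holds. Hence the remainder tends to $0$ in $\rmL^1$.

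\step2{Convergence as $\eps\to0$.} By Corollary~\ref{Cor:Local}~(i), it is enough to consider one shape and a bounded set of coordinates $v$, $s_k-s$, $w_k$, $\omega_k$. Let us fix these coordinates. As $F$ is constant, the velocities depend neither on $x$ nor on $\eps$, and
\[
G_e=G_e^0(x+\eps\,a_e)
\]
for a vector $a_e$ with $|a_e|\le n$ and a function $0\le G_e^0\le1$ with bounded support. The function $G^0_e$ depends on $s$ and $t$ in two ways. One is through $\sfR f(s+\cdot)$, which stays in a compact subset of $\rmL^1_{\rm loc}$ by Proposition~\ref{Prop:Boltz}. The other is through the cut-off times $-s$ and $t-s$, which can be made to converge monotonically along a subsequence of any sequence. The functions $G_e^0$ thus form a relatively compact subset of $\rmL^1(\mathrm dx)$, on which translations are uniformly continuous. We conclude by dominated convergence in the other coordinates.
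\end{proof}

\section{Moment bounds for the irregular spheres}\label{Sec:Lyapunov}

\subsection{A Lyapunov weight}

Let $\mathsf e$ be a unit vector such that $F=|F|\,\mathsf e$. On $\Omega\times\R^3$, we define
\[
m(x,v):=10+E(x,v)-(x+2\,\mathsf e)\cdot v\,.
\]

\begin{lemma}\label{Lem:m} We have $1+|v|^2/4\le m\le14\,(1+|v|^2)$ and
\[
\sfT m\le-\,|v|^2-|F|\le-\,\tfrac1{14}\,|F|\,m\,.
\]
The sum of the values of $m$ for two spheres does not increase when they collide.
\end{lemma}
\begin{proof} The first two bounds follow from $|x+2\,\mathsf e|\le3$. Since $\sfT E=0$, we have $\sfT m=-\,|v|^2-x\cdot F-2\,|F|$. In a collision between spheres at $x$ and $x+\eps\,\omega$, energy and momentum are conserved, while the sum of the terms $x\cdot v$ increases by $\eps\,b$.
\end{proof}

\subsection{The Foster--Lyapunov estimate}

Let us consider the moment
\[
M(t):=\eps^2\,\EE\sum_{i\ {\rm irregular}}m\big(x_i(t),v_i(t)\big)\,.
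\]
When the spheres of a regular cluster $B$ become irregular, we say that $B$ is \emph{converted}. At this time, the sum of $m$ over its spheres is at most $C\,(n+\cE)\lesssim\mathsf w(B)$, where $\mathsf w(B):=2^n\,e^{\cE/2}$. For a time interval $I$, let
\[
J(I):=\eps^2\,\EE\sum_{B\ {\rm converted\ during}\ I}\mathsf w(B)\,.
\]

\begin{proposition}\label{Prop:Lyapunov} There are $\alpha_0>0$ and $c_0>0$ such that, in both cases of Theorem~\ref{Thm:main},
\[
M(t)+J\big([t-1,t]\big)\lesssim\alpha^{-1}\,\eps^{1/80}\quad\forall\,t<T_\eps\,.
\]
\end{proposition}
\begin{proof} Exits only remove positive terms from $M$. By Lemma~\ref{Lem:m}, we have, in the sense of measures,
\begin{equation}\label{FL}
\mathrm dM\le-\,\tfrac1{14}\,|F|\,M\dd t+C\dd J\,,\quad M(0)=0\,.
\end{equation}
Until it is converted, a regular cluster $B$ evolves as if it were alone. Its $n-1$ collisions are the first ones of its own evolution, and they define a tree with infinite horizon. There are three causes of conversion. Let $I$ be an interval of length at most $1$.

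\step1{Two spheres of $B$ collide.} The two arcs involved are not adjacent, because two spheres which leave the same collision move apart. We take one of these arcs as the root. Its flight is in progress during $I$. By~\eqref{Mecke} and Lemma~\ref{Lem:Trees}~(iii), the contribution to $J(I)$ is at most $C\,\eps^{1/40}$.

\step2{A sphere of $B$ causes a refusal.} The arrivals blocked by a given sphere have a rate at most $C\,\alpha$. This rate vanishes unless the sphere is within $\eps$ of $\partial\Omega$. At a given time, the flights located in this layer have measure $\mathfrak m\lesssim\eps$. By~\eqref{Mecke} and~\eqref{TreeBound}, the contribution to $J(I)$ is at most $C\,\eps$.

\step3{A sphere of $B$ collides with an irregular sphere.} Up to this collision, the rest of the gas follows the evolution of $\eta\setminus B$, and the other sphere is irregular in that evolution too. Let $\cS(\eta)$ be the set of flights which have, during $I$, a frontal contact with an irregular sphere of the evolution of $\eta$. Then $B$ has an arc carried by a flight of $\cS(\eta\setminus B)$. Whatever the irregular trajectories are,~\eqref{Contact} and~\eqref{Flight} give
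\[
\mathfrak m\big(\cS(\eta)\big)\lesssim\eps^2\int_I\ \sum_{i\ {\rm irregular}}\jp{v_i(s)}\dd s\,.
\]
Formula~\eqref{Mecke} replaces $\eta\setminus B$ by $\eta$. By~\eqref{TreeBound} and $\jp v\lesssim m$, the contribution to $J(I)$ is at most
\[
C\,\alpha\,\EE\,\mathfrak m\big(\cS(\eta)\big)\lesssim\alpha\int_IM(s)\dd s\,.
\]

\step4{Conclusion.} We have shown that $\mathrm dJ\le C\,\alpha\,M\dd t+\mathrm dS$, where $S$ is a measure which gives a mass at most $C\,\eps^{1/40}$ to any unit interval. The function $M$ is locally bounded, since it is at most $\eps^2$ times the expected sum of $m$ over all past arrivals. By~\eqref{FL} and Gr\"onwall's lemma, there is a constant $C_1$ such that
\[
M(t)\lesssim\eps^{1/40}\int_0^{t+1}e^{(C_1\alpha-|F|/14)\,s}\dd s\,.
\]
If $28\,C_1\,\alpha\le|F|$, the right-hand side is at most $\eps^{1/40}/(C_1\,\alpha)$ for all $t$. In general, it is at most $C\,\alpha^{-1}\,\eps^{1/40}\,e^{C_1\alpha t}$. It remains to take $\alpha_0\le1/(28\,C_1)$ and $c_0=1/(80\,C_1)$.
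\end{proof}

\subsection{Irregular clusters as an obstacle}

Let $t$ be a finite horizon. An \emph{obstacle} $O$ is a finite family of trajectories. Let $|O|_L$ be the measure $\mathrm d\xi$ of the flights of $\cW_L(t)$ which touch $O$ before $t$. With $I:=[t-3\,L^2,t]$, we read from~\eqref{Contact} that
\begin{equation}\label{Obst}
|O|_L\lesssim_L\eps^2\int_I\ \sum_{i\in O}\jp{v_i(s)}\dd s+\eps^3\,\#\{\mbox{arrivals of $O$ during $I$}\}\,.
\end{equation}
Let $O_t$ be the union of the irregular clusters at time $t$, with their whole past.

\begin{corollary}\label{Cor:Obst} For any $L$, we have $\displaystyle\lim_{\eps\to0}\ \sup_{t<T_\eps}\EE\,|O_t|_L=0$.
\end{corollary}
\begin{proof} At a time $s\in I$, a sphere of $O_t$ is either irregular, or a member of a cluster $B$ converted during $[s,t]$. The sum of $\jp{v_i(s)}$ over such a cluster is at most $C\,\mathsf w(B)$. The expected number of arrivals during $I$ is $\lesssim_L\eps^{-2}$. Hence $\EE\,|O_t|_L\lesssim_L\int_IM\dd s+J(I)+\eps$, and Proposition~\ref{Prop:Lyapunov} applies.
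\end{proof}

\section{Decorrelation of the regular clusters}\label{Sec:Decorrelation}

In this section the horizon $t$ is finite, all trees are genuine, and $\nu=\nu_t$. This is a finite measure. We denote by $N(B)$ the number of spheres of $B$ present at time $t$.

\subsection{A hard-core gas of trees}

For a function $u$ on trees with values in $[0,1]$, let
\[
Z(u):=\sum_{k\ge0}\frac1{k!}\int\prod_{i<j}\one_{B_i\sim B_j}\prod_{i=1}^ku(B_i)\,\nu(\mathrm dB_i)\quad\mbox{and}\quad p_u(B):=\frac{Z(u\,u_B)}{Z(u)}\in(0,1]\,,
\]
where $u_O(B'):=\one_{B'\sim O}$ for any obstacle or tree $O$. We also set $q_O:=u_O\,p_{u_O}$.

The law of the arrivals prior to $t$ is proportional to $\widehat\lambda$. By the two properties of clusters in Section~\ref{Sec:Def}, such a set of arrivals is equivalent to its irregular part $O_t$ together with a set of genuine trees which touch neither $O_t$ nor each other. Conditionally on $O_t$, the regular clusters thus form the gas with partition function $Z(u_{O_t})$. Its one-point and two-point densities with respect to $\nu$ are
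\begin{equation}\label{Corr}
q_{O_t}(B)\quad\mbox{and}\quad q_{O_t}(B)\,q_{O_t\cup B}(B')\,.
\end{equation}

Given $u$ and $B$, let $u^r:=u\,\big(u_B+r\,(1-u_B)\big)$ for $r\in[0,1]$. By differentiating $\log Z(u^r)$ with respect to $r$, we obtain the recursion
\begin{equation}\label{Rec}
-\log p_u(B)=\int_0^1\int_{B'\not\sim B}u(B')\,p_{u^r}(B')\,\nu(\mathrm dB')\dd r\,.
\end{equation}

\subsection{Comparison with the Boltzmann damping}

\begin{proposition}\label{Prop:Decorr} Let $\alpha$ be small enough and $L\ge1$. For any obstacle $O$, we have
\[
\mathcal D(O):=\eps^2\int N(B)\,\big|q_O(B)-e^{-\theta(B)}\big|\,\nu(\mathrm dB)\le C\,L^{-1/10}+C_L\,|O|_L+\gamma_L(\eps)\,,
\]
where $C_L$ and $\gamma_L(\eps)$ depend neither on $t$ nor on $O$, and $\gamma_L(\eps)\to0$ as $\eps\to0$.
\end{proposition}
\begin{proof} We show that $e^{-\theta}$ almost solves~\eqref{Rec}, and iterate.

\step1{Consistency.} Let $\mathsf k(B,B')$ be the number of frontal contacts between $B$ and $B'$. It vanishes if $B\sim B'$, and each pair of arcs contributes at most $1$. By rooting $B'$ at the arc in contact, we deduce from~\eqref{Contact} and~\eqref{Series} that
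\[
\int\mathsf k(B,B')\,e^{-\theta(B')}\,\nu(\mathrm dB')=\sum_{e\in B}\int_e\iint b\,f^\eps_t\big(s,x(s)+\eps\,\omega,w\big)\dd w\dd\omega\dd s\,,
\]
where densities are extended by $0$ outside $\Omega$. For a flight, let
\[
\varrho:=\int\one_{0<s<t}\iint b\,\big|f^\eps_t\big(s,x(s)+\eps\,\omega,w\big)-f\big(s,x(s),w\big)\big|\dd w\dd\omega\dd s\,,
\]
and let $\varrho(B)$ be the sum of $\varrho$ over the arcs of $B$. By the definition of $\theta$,
\begin{equation}\label{Cons}
\Big|\theta(B)-\int_{B'\not\sim B}e^{-\theta(B')}\,\nu(\mathrm dB')\Big|\le\varrho(B)+\int_{B'\not\sim B}|\mathsf k(B,B')-1|\,\nu(\mathrm dB')\,.
\end{equation}
The map $s\mapsto f(s)$ is continuous and has a limit at infinity in $\rmL^1(\jp v\dd x\dd v)$. Translations in $x$ are thus uniformly continuous on its range. Together with Lemma~\ref{Lem:Series} and Liouville's theorem, this gives
\begin{equation}\label{Rho}
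\lim_{\eps\to0}\ \sup_{t>0}\int_{\cW_L(t)}\varrho\dd\xi=0\,.
\end{equation}

\step2{Iteration.} For $a$, $\theta\ge0$, we have
\[
|e^{-a}-e^{-\theta}|\le|a-\theta|\int_0^1e^{-r\theta}\dd r\le\frac{2\,|a-\theta|}{1+\theta}\,.
\]
Let $\Delta_u:=|p_u-e^{-\theta}|\le1$. We deduce from~\eqref{Rec} and~\eqref{Cons} that
\begin{multline}\label{Iter}
\Delta_u(B)\le\min\{1,2\,\varrho(B)\}\\
+\frac2{1+\theta(B)}\int_{B'\not\sim B}\Big(|\mathsf k(B,B')-1|+1-u(B')+\int_0^1\Delta_{u^r}(B')\dd r\Big)\,\nu(\mathrm dB')\,.
\end{multline}
On chains $(B_0,\dots,B_j)$, let us introduce the measure
\[
\mu_j:=\eps^2\,N(B_0)\,\nu(\mathrm dB_0)\prod_{i=1}^j\frac{2\,\one_{B_i\not\sim B_{i-1}}}{1+\theta(B_{i-1})}\,\nu(\mathrm dB_i)\,.
\]
The factor $N(B_0)$ counts the choices of a root in $B_0$ which is in progress at time $t$. By~\eqref{Lower} and~\eqref{Flight}, any arc $e$ of $B$ satisfies $\theta(B)\ge c\,\alpha\,(\ell_e-16)$. Hence
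\[
\frac2{1+\theta(B)}\le\frac{C_0}{1+\alpha\,\ell_e}
\]
for a constant $C_0\ge1$ which does not depend on $\alpha$. With $A=4\,C_0$, the measure $n^2\sum_j\mu_j$ is thus dominated by the measure of Corollary~\ref{Cor:Local}. In particular, the mass of $\mu_j$ tends to $0$ as $j\to+\infty$.

We start from $|q_O-e^{-\theta}|\le1-u_O+\Delta_{u_O}$ and apply~\eqref{Iter} repeatedly. When the term $1-u(B_j)$ appears, the function $u$ differs from $u_O$ only on trees which touch one of $B_0,\dots,B_{j-2}$. We obtain
\[
\mathcal D(O)\le\sum_{j\ge0}\int\Big(\one_{B_j\not\sim O}+\min\{1,2\,\varrho(B_j)\}+\sum_{i\le j-2}\one_{B_j\not\sim B_i}+\one_{j\ge1}\,|\mathsf k(B_{j-1},B_j)-1|\Big)\dd\mu_j\,.
\]

\step3{Estimate of the sum.} The integrand is at most $C\,n^2$. By Corollary~\ref{Cor:Local}~(i), the chains which are not $L$-bounded contribute at most $C\,L^{-1/10}$. On $L$-bounded chains, the first two terms contribute at most $C_L\,\big(|O|_L+\int_{\cW_L(t)}\varrho\dd\xi\big)$, by Corollary~\ref{Cor:Local}~(iii). The last two terms vanish unless the chain is degenerate, so they contribute at most $C_L\,\eps^{1/40}$, by Corollary~\ref{Cor:Local}~(ii). We conclude with~\eqref{Rho}.
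\end{proof}

\section{Conclusion: proofs of Theorem~\ref{Thm:main} and Corollary~\ref{Cor:NESS}}

We now fix $\alpha_0$ so small that all previous statements apply. Section~\ref{Sec:Lyapunov} shows that the irregular clusters are negligible, both as a part of the gas and as an obstacle. Sections~\ref{Sec:Trees} and~\ref{Sec:Decorrelation} identify what is left.

\begin{proof}[Proof of Theorem~\ref{Thm:main}] Let $|\varphi|\le1$ and $t<T_\eps$. Below, $o(1)$ denotes a quantity which tends to $0$ with $\eps$, uniformly in $\varphi$ and $t$. For a tree $B$, let $\Phi(B)$ be the sum of $\varphi$ over its spheres at time $t$, so that $|\Phi|\le N$. Let
\[
X:=\eps^2\sum_{B\ {\rm regular\ cluster}}\Phi(B)\quad\mbox{and}\quad\overline X:=\eps^2\int\Phi\,e^{-\theta}\dd\nu=\iint\varphi\,f^\eps_t(t)\dd x\dd v\,.
\]
Since $m\ge1$, Proposition~\ref{Prop:Lyapunov} gives $\EE\,|\int\varphi\dd\pi^\eps_t-X|\le M(t)=o(1)$. By Lemma~\ref{Lem:Series}, we have $\overline X=\iint\varphi\,f(t)\dd x\dd v+o(1)$. It remains to compare $X$ with $\overline X$.

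By~\eqref{TreeBound}, we have $\eps^2\int N\,\mathsf w\dd\nu\lesssim1$. In particular, $|\overline X|\lesssim1$ and $\eps^4\int\Phi^2\dd\nu\lesssim\eps^2$. Using~\eqref{Corr}, we find
\[
|\EE X-\overline X|\le\EE\,\mathcal D(O_t)
\]
and
\[
\big|\EE X^2-\overline X^2\big|\lesssim\eps^2+\EE\,\mathcal D(O_t)+\eps^2\int N(B)\,\EE\,\mathcal D(O_t\cup B)\,\nu(\mathrm dB)\,.
\]
According to~\eqref{Obst}, $|O_t\cup B|_L\le|O_t|_L+C_L\,\eps^2\,\mathsf w(B)$. By Proposition~\ref{Prop:Decorr} and Corollary~\ref{Cor:Obst}, both right-hand sides are at most $C\,L^{-1/10}+o(1)$ for any fixed $L$. As $L$ is arbitrary, $\EE\,|X-\overline X|^2=o(1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:NESS}] Statement (b) follows from Theorem~\ref{Thm:main}~(b) and Proposition~\ref{Prop:Boltz}.

To prove (a), let us fix $\eps$. The gas is a Markov process on the set of finite configurations from which its evolution is almost surely defined. This set contains the empty configuration and has full Lebesgue measure. Let $P_t$ be the transition kernel and let $V:=\sum_im(x_i,v_i)$, where the sum now runs over all spheres. Since $F\neq0$, Lemma~\ref{Lem:m} gives
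\[
P_tV\le e^{-|F|\,t/14}\,V+K_\eps\quad\forall\,t\ge0
\]
for a finite constant $K_\eps$. Let $R:=4\,K_\eps+2$, and choose $T$ such that $R\,e^{-|F|\,T/14}<1$. If $V\le R$ and if there is no arrival during a time $T$, then $V<1$ at the end of this time, which means that the domain is empty. On $\{V\le R\}$, the kernel $P_T$ thus dominates a fixed positive multiple of the Dirac mass at the empty configuration.

We use Harris' theorem in the form of~\cite{HM}. Assume that a Markov kernel satisfies $PV\le\gamma\,V+K$ with $\gamma<1$, and that it dominates a fixed non-zero measure on $\{V\le R\}$ for some $R>2\,K/(1-\gamma)$. Then it has a unique invariant probability measure, to which its iterates converge in total variation. This applies to $P_T$ with $\gamma=1/2$. By uniqueness, the invariant measure of $P_T$ is invariant under every $P_t$. The convergence holds along all times because $P_t$ contracts the total variation.

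Finally, we let $t\to+\infty$ in the gas started from the empty configuration. Expectations of nonnegative functions are lower semicontinuous for the total variation, and $f(t)\to f_\star$ in $\rmL^1$. Hence
\[
\sfd(\pi^\eps_\star,f_\star)\le\sup_{t\ge0}\sfd\big(\pi^\eps_t,f(t)\big)\,,
\]
and the right-hand side tends to $0$ with $\eps$ by Theorem~\ref{Thm:main}~(a).
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{Ale} R.~K.~Alexander, \emph{The infinite hard sphere system}, Ph.D. thesis, University of California, Berkeley, 1975.

\bibitem{BNPP} G.~Basile, A.~Nota, F.~Pezzotti, and M.~Pulvirenti, \emph{Derivation of the Fick's law for the Lorentz model in a low density regime}, Comm. Math. Phys., 336 (2015), pp.~1607--1636.

\bibitem{BGS} T.~Bodineau, I.~Gallagher, and L.~Saint-Raymond, \emph{The Brownian motion as the limit of a deterministic system of hard-spheres}, Invent. Math., 203 (2016), pp.~493--553.

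\bibitem{BGSS} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond, and S.~Simonella, \emph{Cluster expansion for a dilute hard sphere gas dynamics}, J. Math. Phys., 63 (2022), 073301.

\bibitem{BLR} F.~Bonetto, J.~L.~Lebowitz, and L.~Rey-Bellet, \emph{Fourier's law: a challenge to theorists}, in Mathematical Physics 2000, Imperial College Press, 2000, pp.~128--150.

\bibitem{BDZ} E.~Bouin, J.~Dolbeault, and L.~Ziviani, \emph{Weighted $\rmL^2$ bounds for kinetic Fokker-Planck equations and hypocoercivity}, arXiv preprint, August 2026.

\bibitem{CP} S.~Caprino and M.~Pulvirenti, \emph{The Boltzmann--Grad limit for a one-dimensional Boltzmann equation in a stationary state}, Comm. Math. Phys., 177 (1996), pp.~63--81.

\bibitem{CPW} S.~Caprino, M.~Pulvirenti, and W.~Wagner, \emph{Stationary particle systems approximating stationary solutions to the Boltzmann equation}, SIAM J. Math. Anal., 29 (1998), pp.~913--934.

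\bibitem{CIP} C.~Cercignani, R.~Illner, and M.~Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{DHM1} Y.~Deng, Z.~Hani, and X.~Ma, \emph{Long time derivation of the Boltzmann equation from hard sphere dynamics}, arXiv:2408.07818.

\bibitem{DHM2} Y.~Deng, Z.~Hani, and X.~Ma, \emph{Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory}, arXiv:2503.01800.

\bibitem{Dol} T.~Dolmaire, \emph{About Lanford's theorem in the half-space with specular reflection}, Kinet. Relat. Models, 16 (2023), pp.~207--268.

\bibitem{EM} R.~Esposito and R.~Marra, \emph{Stationary non equilibrium states in kinetic theory}, J. Stat. Phys., 180 (2020), pp.~773--809.

\bibitem{GST} I.~Gallagher, L.~Saint-Raymond, and B.~Texier, \emph{From Newton to Boltzmann: Hard Spheres and Short-range Potentials}, European Mathematical Society, 2013.

\bibitem{GKI} S.~Goldstein, C.~Kipnis, and N.~Ianiro, \emph{Stationary states for a mechanical system with stochastic boundary conditions}, J. Stat. Phys., 41 (1985), pp.~915--939.

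\bibitem{HM} M.~Hairer and J.~C.~Mattingly, \emph{Yet another look at Harris' ergodic theorem for Markov chains}, in Seminar on Stochastic Analysis, Random Fields and Applications VI, Birkh\"auser, 2011, pp.~109--117.

\bibitem{IP} R.~Illner and M.~Pulvirenti, \emph{Global validity of the Boltzmann equation for two- and three-dimensional rare gas in vacuum: erratum and improved result}, Comm. Math. Phys., 121 (1989), pp.~143--146.

\bibitem{Lan} O.~E.~Lanford III, \emph{Time evolution of large classical systems}, in Dynamical Systems, Theory and Applications, Lecture Notes in Phys. 38, Springer, 1975, pp.~1--111.

\bibitem{LP} G.~Last and M.~Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2018.

\bibitem{LB} C.~Le Bihan, \emph{Boltzmann--Grad limit of a hard sphere system in a box with isotropic boundary conditions}, Discrete Contin. Dyn. Syst., 42 (2022), pp.~1903--1932.

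\bibitem{LS} J.~L.~Lebowitz and H.~Spohn, \emph{Transport properties of the Lorentz gas: Fourier's law}, J. Stat. Phys., 19 (1978), pp.~633--654.

\bibitem{Mas} N.~B.~Maslova, \emph{Nonlinear Evolution Equations: Kinetic Approach}, World Scientific, 1993.

\bibitem{MP} M.~Michelen and W.~Perkins, \emph{Analyticity for classical gasses via recursion}, Comm. Math. Phys., 399 (2023), pp.~367--388.

\bibitem{OAI} OpenAI, \emph{Hard-sphere fluctuations on the regular Boltzmann lifespan}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{PSW} R.~I.~A.~Patterson, S.~Simonella, and W.~Wagner, \emph{Kinetic theory of cluster dynamics}, Phys. D, 335 (2016), pp.~26--32.

\bibitem{Sin} Ya.~G.~Sinai, \emph{Construction of dynamics in one-dimensional systems of statistical mechanics}, Theoret. and Math. Phys., 11 (1972), pp.~487--494.

\end{thebibliography}}

\end{document}
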